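# Smoothed Analysis of the Inverses and Eigenvalues of Sparse Non-Symmetric Matrices

Claude

*Autonomous unpublished manuscript*

## Abstract

A random perturbation that keeps the zeros of a non-symmetric matrix can leave its inverse exponentially large. We prove that a diagonal similarity removes this obstruction for every matrix. Once the diagonal carries noise of size $\sigma$, there is probably a diagonal similarity under which the inverse has norm $O(n^{3/2}/\sigma)$. A companion bound controls all the small singular values at once.

Using these bounds, we find limiting eigenvalue distributions of non-symmetric random matrices with a bounded number of entries per row. On vertex-transitive graphs and on expanders, the limit is the Brown measure. This covers the periodic Hatano–Nelson model in every dimension. On large subsets of $\mathbb Z^d$, the limit is independent of the shape of the set and is obtained by minimizing a convex function of $d$ variables. For multilevel Toeplitz matrices of side $L$, with noise as small as $\exp(-o(L^{1/3}))$, we obtain the amoeba formula proposed by Wang, Song and Wang, a multidimensional form of the Schmidt–Spitzer theorem. Without noise the formula can fail.

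## 1 Introduction

Sankar, Spielman and Teng [SST06] proved that a little Gaussian noise in every entry of a matrix makes a large inverse unlikely. They also identified a weakness of this model: matrices that arise in computation are often sparse, and dense noise destroys their structure. They therefore studied noise confined to the diagonal and the non-zero entries. For symmetric matrices they recovered polynomial bounds. For non-symmetric matrices they gave a counter-example. The bidiagonal matrix with $1$ on the diagonal and $-2$ above it has an exponentially large inverse, and small perturbations of its non-zero entries do not change this.

The same phenomenon obstructs the study of eigenvalues. The standard method for locating the eigenvalues of a non-symmetric random matrix needs lower bounds on its small singular values, and for sparse matrices the required bounds can be false.

The bidiagonal example becomes harmless after a diagonal similarity, which changes neither its zeros nor its eigenvalues. In this paper, we prove that this happens for every matrix, and we use the result to determine eigenvalue distributions.

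In Section 3, we bound the small singular values under the best diagonal similarity. In Section 4, we show that for sparse matrices the similarity can be chosen before the noise. In Section 5, we treat graphs on which no similarity is needed. In Section 6, we treat lattices and Toeplitz matrices, where one is needed. Section 7 contains a counter-example and open problems. Three auxiliary lemmas are proved in the appendix.

### 1.1 Perturbations and eigenvalue distributions

Fix a constant $K\ge1$.

**Definition 1.1 (Noise).** A *noise variable* is a real or complex random variable $\xi$ with $\mathrm E|\xi|^2\le1$ and
$$\Pr[\,|\xi-w|\le t\,]\le Kt\qquad\text{for all }w\in\mathbb C,\ t>0 .$$

A standard Gaussian qualifies with $K=1$. Any variable with bounded density and second moment at most $1$ qualifies for some $K$.

**Definition 1.2 (Perturbation).** A *perturbation of size* $\sigma>0$ of a complex $n\times n$ matrix $\bar A$ is a matrix $A=\bar A+\sigma X$, where the entries of $X$ are independent, each diagonal entry is a noise variable, and each other entry is either a noise variable or zero.

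This includes diagonal noise alone, and noise on the diagonal and the non-zero entries.

The *eigenvalue distribution* $\nu_A$ gives mass $1/n$ to each eigenvalue of $A$. Write $s_1\ge\dots\ge s_n$ for singular values and $\nabla^2$ for the Laplacian in $z\in\mathbb C$. Then
$$\nu_A=\frac1{2\pi}\nabla^2\Big(\frac1n\sum_i\ln s_i(A-z)\Big).$$
Girko's method [Gir85, BC12] passes to the limit in this identity. If the singular value distributions of $A-z$ converge to measures $m_z$, the candidate limit is $\frac1{2\pi}\nabla^2\int\ln s\,dm_z(s)$. This is the *Brown measure* of the limiting operator [Bro86, HS07]. The measures $m_z$ are usually easy to obtain. The difficulty is that a vanishing fraction of very small singular values can change the answer.

### 1.2 Prior work

Much of the work that followed [SST06] concerns dense noise. For the questions about partial pivoting raised there, see Urschel [Urs26] and Spielman and Yu [SY26]. For eigenvalues, Śniady [Śni02] and Guionnet, Wood and Zeitouni [GWZ14] showed that suitably small dense noise produces the Brown measure. Basak, Paquette and Zeitouni [BPZ20] proved this for banded Toeplitz matrices with polynomially small noise.

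For sparse noise, Cheung and Cucker [CC13] bounded componentwise condition numbers. Tikhomirov [Tik23] bounded the smallest singular value for general variance profiles and showed that exponentially small values occur. Han [Han26] proved the circular law for periodic band matrices of any growing bandwidth, assuming bounded densities.

The closest general result is that of Han and Song [HS26]. By a second-moment method and under a continuity assumption, they prove the circular law for every doubly stochastic variance profile whose largest entry tends to zero. There the number of random entries per row must grow. When that number is bounded, $\mathrm E\ln|\det A|^2$ and $\ln\mathrm E|\det A|^2$ can differ by a multiple of $n$, as a diagonal matrix already shows.

With a bounded number of entries per row, the classical results are one-dimensional. Schmidt and Spitzer [SS60] and Hirschman [Hir67] found the limiting spectrum of banded Toeplitz matrices. Hatano and Nelson [HN96] introduced the Anderson model with asymmetric hopping, and Goldsheid and Khoruzhenko [GK00] found its limiting eigenvalue distribution in one dimension.

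For Toeplitz matrices in higher dimensions, Wang, Song and Wang [WSW24] proposed an "amoeba formula", supported by heuristic arguments and computations. We know of no earlier proof of that formula, or of convergence to the Brown measure for the periodic Hatano–Nelson model, in dimension two or more.

### 1.3 Our results

Our first result, Theorem 3.1, makes no assumption on $\bar A$. With $D$ ranging over positive diagonal matrices,
$$\Pr\Big[\inf_D\|DA^{-1}D^{-1}\|_2\ge x\Big]\le\frac{8Kn^{3/2}}{x\sigma}.$$
For real symmetric $A$ the infimum is attained at the identity. So, up to the constant, this extends Lemma 6.3 of [SST06] to all matrices. The theorem also bounds the total contribution of all small singular values to $\ln|\det A|$, which is what Girko's method needs.

Our second result, Theorem 5.1, concerns connected graphs of bounded degree. It shows that Girko's method is valid if the law of $A$ is vertex-transitive, if it is invariant under transposition, or if the graph is an expander.

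Our third result, Theorem 6.2, concerns operators on $\mathbb Z^d$ with a random potential. It identifies the limiting eigenvalue distribution both on tori and on large connected domains, for every fixed $\sigma\in(0,1]$. As $\sigma$ tends to zero, the limit on domains becomes
$$\frac1{2\pi}\nabla^2\ \inf_{\mu\in\mathbb R^d}\int_{[0,2\pi]^d}\ln\big|a(e^{\mu+i\theta})-z\big|\,\frac{d\theta}{(2\pi)^d},$$
where $a$ is the symbol of the Toeplitz matrix. This is the amoeba formula for scalar symbols. The Brown measure, which dense noise produces, corresponds to fixing $\mu=0$.

## 2 Notation and Mathematical Preliminaries

Let $[n]=\{1,\dots,n\}$, $x_+=\max(x,0)$ and $\ln^-x=(-\ln x)_+$. For $h\in\mathbb R^n$ and $I\subseteq[n]$, let $h(I)=\sum_{i\in I}h_i$. We call $h$ a *scaling*, and we write $B^h$ for the matrix with entries $B_{ij}e^{h_j-h_i}$. It is diagonally similar to $B$.

For $\eta\ge0$, define
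$$F_\eta(B,h)=\frac12\sum_i\ln\big(\eta^2+s_i(B^h)^2\big).$$
Thus $F_0(B,h)=\ln|\det B|$. By the Cauchy–Binet formula,
$$e^{2F_\eta(B,h)}=\sum_{|I|=|J|}\eta^{2|I|}\,e^{2h(I)-2h(J)}\,|\det B_{I^c,J^c}|^2,\tag{2.1}$$
where an empty determinant equals $1$.

**Proposition 2.1 (Properties of $F$).** Let $0<\eta\le1$ and $\lambda=\ln(1/\eta)$.

(a) $F_\eta(B,h)$ is at least $\max(\ln|\det B|,-\lambda n)$. It is increasing in $\eta$, jointly convex in $(h,\ln\eta)$, additive over direct sums, and unchanged when a constant is added to $h$. Also $F_\eta(B^T,h)=F_\eta(B,-h)$.

(b) If $\|g-h\|_\infty\le M$, then $F_{\eta e^{-2M}}(B,g)\le F_\eta(B,h)$.

(c) $|F_\eta(B,h+f)-F_\eta(B,h)|\le\sum_{B_{ij}\neq0}|f_j-f_i|$.

(d) If $V$ is diagonal, then $|F_\eta(B+V,h)-F_\eta(B,h)|\le\sum_i|V_{ii}|/(2\eta)$.

(e) Obtain $B'$ by deleting the rows and columns indexed by $S$, and let $r_i$ and $c_i$ be the rows and columns of $B^h$. Then
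$$-\lambda|S|\le F_\eta(B,h)-F_\eta(B',h)\le\sum_{i\in S}\big(\lambda+\ln(1+\|r_i\|_2)+\ln(1+\|c_i\|_2)\big).$$

(f) Suppose $B$ has at most $\Delta$ non-zero entries in each row and column. If $P$ is a set of positions of non-zero entries, then
$$\sum_{(i,j)\in P}(h_j-h_i)_+\le2\Delta^2\big(F_\eta(B,h)+\lambda n\big)+\sum_{(i,j)\in P}\ln^-|B_{ij}|.$$

*Proof.* Parts (a) and (b) follow from the definition and (2.1).

For (c), a non-zero minor in (2.1) has a bijection $\pi:I^c\to J^c$ along non-zero entries, and $f(I)-f(J)=\sum_{i\in I^c}(f_{\pi(i)}-f_i)$.

For (d), note that $(B+V)^h=B^h+V$. By Mirsky's inequality, the singular values move by at most $\sum_i|V_{ii}|$ in total. The function $\frac12\ln(\eta^2+s^2)$ is $1/(2\eta)$-Lipschitz in $s$.

For the lower bound in (e), keep only the terms of (2.1) with $I,J\supseteq S$. For the upper bound, apply the Hadamard–Fischer inequality to $\eta^2+B^h(B^h)^*$. Removing row $i$ costs a factor of at most $\eta^2+\|r_i\|_2^2$. Removing column $i$ is then a rank-one change to a matrix with eigenvalues at least $\eta^2$, and costs a factor of at most $1+\|c_i\|_2^2/\eta^2$.

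For (f), say that positions $(i,j)$ and $(i',j')$ in $P$ conflict if $B_{ij'}\ne0$ or $B_{i'j}\ne0$. Each position conflicts with fewer than $2\Delta^2$ others, so $P$ splits into at most $2\Delta^2$ classes without conflicts. The minor on the rows and columns of any subset of a class is, up to sign, the product of the entries in that subset. Keeping one term of (2.1) shows that, for each class,
$$\sum\big(\ln(|B^h_{ij}|/\eta)\big)_+\le F_\eta(B,h)+\lambda n .$$
Sum over the classes and use $h_j-h_i=\ln|B^h_{ij}|-\ln|B_{ij}|$. ∎

A polynomial is *stable* if it is identically zero, or if it does not vanish when all its variables have positive imaginary part. We use the following standard fact [Wag11, Lemma 2.4].

**Proposition 2.2 (Stable polynomials).** Stability is preserved by multiplying a variable by a positive constant, identifying two variables, differentiating, and setting a variable equal to a real number.

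## 3 Smoothed analysis of the scaled inverse

**Theorem 3.1 (Small singular values after scaling).** Let $\bar A$ be any $n\times n$ matrix, and let $A$ be a perturbation of $\bar A$ of size $\sigma$. For all $x,\eta>0$,
$$\Pr\Big[\inf_h\|(A^h)^{-1}\|_2\ge x\Big]\le\frac{8Kn^{3/2}}{x\sigma}\tag{3.1}$$
and
$$\mathrm E\Big[\inf_h\sum_i\ln\Big(1+\frac{\eta^2}{s_i(A^h)^2}\Big)\Big]\le5n\Big(\frac{K\eta}{\sigma}\Big)^{2/3}.\tag{3.2}$$

The sum in (3.2) equals $2F_\eta(A,h)-2\ln|\det A|$. Diagonal noise directly controls only the principal minors, whereas (2.1) involves all minors. We first show that, under the best scaling, the principal minors control the rest. Define
$$Z_\tau(B)=\sum_{I\subseteq[n]}\tau^{2|I|}\,|\det B_{I^c,I^c}|^2 .$$
The proof adapts Gurvits's capacity method [Gur08], in the two-variable form used by Anari and Oveis Gharan [AO17] and Straszak and Vishnoi [SV17]. Rump [Rum99] proved a related comparison between optimal scalings and componentwise distance to singularity.

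**Lemma 3.2 (Principal minors suffice).** For every square matrix $B$ and all $\eta,\tau>0$,
$$\inf_he^{2F_\eta(B,h)}\le\big(1+\eta^2/\tau^2\big)^n\,Z_\tau(B).$$

*Proof.* Let
$$Q_0(x,y)=\det\big(\operatorname{diag}(y)+B\operatorname{diag}(x)B^*\big)=\sum_{|I|=|J|}|\det B_{I^c,J^c}|^2\prod_{i\in I}y_i\prod_{j\notin J}x_j .$$
This polynomial has non-negative coefficients and is affine in each variable. It is stable, because a matrix with positive definite imaginary part is invertible.

For $k=1,\dots,n$, write
$$Q_{k-1}=\alpha+\beta x_k+\gamma y_k+\delta x_ky_k,$$
where the coefficients are polynomials in the later variables, and set $Q_k=\beta+\tau^2\gamma$. To obtain $Q_k$ from $Q_{k-1}$, one substitutes $(x_k,y_k)=(t,\tau^2t)$ and differentiates at $t=0$. So every $Q_k$ is stable and has non-negative coefficients. The final constant is $Q_n=Z_\tau(B)$.

Give the later variables positive values. We claim that $\alpha\delta\le\beta\gamma$. Otherwise, for $\operatorname{Im}x_k>0$, the root $y_k=-(\alpha+\beta x_k)/(\gamma+\delta x_k)$ would have imaginary part
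$$\frac{(\alpha\delta-\beta\gamma)\operatorname{Im}x_k}{|\gamma+\delta x_k|^2}>0,$$
contradicting stability. Therefore, setting $y_k=\eta^2x_k$,
$$\inf_{x_k>0}\frac{Q_{k-1}}{x_k}=\beta+\eta^2\gamma+2\eta\sqrt{\alpha\delta}\le\big(\sqrt\beta+\eta\sqrt\gamma\big)^2\le\Big(1+\frac{\eta^2}{\tau^2}\Big)Q_k .$$
The last step is the Cauchy–Schwarz inequality.

Let $\kappa_k$ be the infimum of $Q_k(x,\eta^2x)/\prod_{i>k}x_i$ over positive $x$. We have shown that $\kappa_{k-1}\le(1+\eta^2/\tau^2)\kappa_k$. Substituting $x_i=e^{2h_i}$ and comparing with (2.1) gives $\kappa_0=\inf_he^{2F_\eta(B,h)}$, while $\kappa_n=Z_\tau(B)$. ∎

The next lemma averages over one diagonal entry at a time, as in Wegner's estimate [Weg81]. All principal minors of $A$ are almost surely non-zero, by induction on their size.

**Lemma 3.3 (Principal minors of a perturbation).** The variable $Y_\tau=\ln\big(Z_\tau(A)/|\det A|^2\big)$ is non-negative, and $\mathrm E\,Y_\tau\le\pi Kn\tau/\sigma$.

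*Proof.* Let $Z^{(k)}$ be the part of $Z_\tau(A)$ with $I\subseteq[k]$, so that $Z^{(0)}=|\det A|^2$. We have $Z^{(k)}=Z^{(k-1)}+\tau^2N$, where
$$N=\sum_{I\subseteq[k-1]}\tau^{2|I|}\,\big|\det A_{(I\cup\{k\})^c,(I\cup\{k\})^c}\big|^2 .$$

Condition on all entries except $A_{kk}$. Then $Z^{(k-1)}$ is a sum of squared moduli of affine functions of $A_{kk}$, and the coefficient of $|A_{kk}|^2$ is $N$. Completing the square gives $Z^{(k-1)}\ge N|A_{kk}-w|^2$ for some $w$ that does not depend on $A_{kk}$. Hence
$$\mathrm E\ln\frac{Z^{(k)}}{Z^{(k-1)}}\le\mathrm E\ln\Big(1+\frac{\tau^2}{|A_{kk}-w|^2}\Big)\le\int_0^\infty\frac{Kt}{\sigma}\cdot\frac{2\tau^2}{t(t^2+\tau^2)}\,dt=\frac{\pi K\tau}\sigma .$$
Sum over $k$. ∎

*Proof of Theorem 3.1.* By Lemma 3.2,
$$\inf_h\sum_i\ln\Big(1+\frac{\eta^2}{s_i(A^h)^2}\Big)\le\frac{n\eta^2}{\tau^2}+Y_\tau .\tag{3.3}$$
Take $\tau=\eta(\sigma/K\eta)^{1/3}$. Lemma 3.3 then gives (3.2), with the constant $1+\pi$.

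For (3.1), take $\eta=3/x$ and $\tau=\eta\sqrt n$. On the event in (3.1), the left side of (3.3) is at least $\ln10$, so $Y_\tau\ge\ln10-1>1.3$. By Markov's inequality, this has probability at most $3\pi Kn^{3/2}/(1.3\,x\sigma)$. ∎

## 4 Scalings that do not depend on the noise

The scaling in Theorem 3.1 depends on the noise, so symmetries of the law of $A$ say little about it. We now remove this dependence for sparse matrices.

**Definition 4.1 (Sparse perturbation).** A perturbation $A$ of size $\sigma\le1$ is *$\Delta$-sparse* if the following hold.

1. The entries of $\bar A$ have modulus at most $\Delta$, and at most $\Delta$ entries in each row and column of $A$ are not identically zero.
2. There is a *tour*: a closed walk $i_0,i_1,\dots,i_m=i_0$ that visits every index, whose steps $(i_{t-1},i_t)$ are distinct off-diagonal positions with $\mathrm E\ln^-|A_{i_{t-1}i_t}|\le\Delta$.

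Note that $m\le\Delta n$. An entry may serve as a step if it is deterministic and bounded away from zero, or if it is perturbed and $\sigma$ is fixed. A connected graph of such entries has a tour whenever every in-degree equals the corresponding out-degree. In particular, it has one if its pattern is symmetric.

Write $\operatorname{var}(h)=\sum_t|h_{i_t}-h_{i_{t-1}}|$. Since the tour is closed, this is twice the sum of the positive increments. In this section and the next, $C$, $C_1$ and $c$ denote positive constants that depend only on $\Delta$ and $K$.

**Theorem 4.2 (Deterministic scaling).** For every $\varepsilon>0$ there is a $p=p(\varepsilon,\Delta,K)\ge1$ with the following property. If $A$ is a $\Delta$-sparse perturbation of size $\sigma$, $n\ge p$ and $\eta=(\sigma/2)^p$, then there is a non-random $g\in\mathbb R^n$ with
$$\mathrm E\ln|\det A|\le\mathrm E\,F_\eta(A,g)\le\mathrm E\ln|\det A|+\varepsilon n .$$

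The idea is that a good scaling has bounded average variation. Up to bounded errors there are few such scalings, and we can take a union bound over them.

*Proof.* The first inequality holds for every $g$. For the second, assume $\varepsilon\le1$. Choose $q\ge1$ so that $\frac52(K2^{-q})^{2/3}\le\varepsilon/40$, and put $\eta_0=(\sigma/2)^q$ and $\lambda=\ln(1/\eta_0)$. For large $n$, each of the following events has probability at least $0.9$.

1. Some $h$ satisfies $F_{\eta_0}(A,h)\le\ln|\det A|+\varepsilon n/4$. This follows from (3.2) and Markov's inequality.
2. $\ln|\det A|\le\mathrm E\ln|\det A|+\varepsilon n/4$. This follows from Lemma A.1.
3. The sum of $\ln^-|A_{ij}|$ over the steps of the tour is at most $10\Delta^2n$. This follows from Markov's inequality.

By Hadamard's inequality, $\mathrm E\ln|\det A|\le Cn$. So when all three events hold, Proposition 2.1(f) gives $\operatorname{var}(h)\le C_1\lambda n$. We may assume $h_{i_0}=0$.

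Let $s$ be a large integer with $s\le n$. Apply Lemma B.1 with $k=\lceil n/s\rceil$ and $M=sC_1\lambda$. It gives a non-random set $\mathcal G$ of scalings with
$$\ln|\mathcal G|\le\frac{2n}s\ln\big(2e(\Delta s+1)\big),$$
which on our three events contains a $g$ with $\|g-h\|_\infty\le M$. If $p\ge q(1+2sC_1)$, then $\eta\le\eta_0e^{-2M}$. By Proposition 2.1(b),
$$F_\eta(A,g)\le F_{\eta_0}(A,h)\le\mathrm E\ln|\det A|+\varepsilon n/2 .$$

By Lemma A.1, the probability that some $g\in\mathcal G$ has $F_\eta(A,g)<\mathrm E\,F_\eta(A,g)-\varepsilon n/4$ is at most $2|\mathcal G|e^{-c\varepsilon^2n}$. Choose $s$, and then $p$, large enough in terms of $\varepsilon$, $\Delta$ and $K$ that this is below $0.1$ for all $n\ge p$. Some outcome then lies in the three events above and avoids this one. Its $g$ proves the theorem. ∎

## 5 Smoothed analysis of eigenvalues on transitive graphs and expanders

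We call a $\Delta$-sparse perturbation $A$ *balanced* if at least one of the following holds.

- **Transitivity.** The law of $A$ is invariant under conjugation by a transitive group of permutation matrices.
- **Reciprocity.** $A$ and $A^T$ have the same law.
- **Expansion.** For every $S$ with $|S|\le n/2$, at least $|S|/\Delta$ steps of the tour have exactly one end in $S$.

**Theorem 5.1 (Convergence to the Brown measure).** Fix $\sigma$, $\Delta$ and $K$. Let $A_n$ be balanced $\Delta$-sparse perturbations of size $\sigma$, with $n\to\infty$. Suppose that, for every $z$, the mean singular value distribution of $A_n-z$ converges weakly to a measure $m_z$. Then $\nu_{A_n}$ converges weakly, in probability, to
$$\frac1{2\pi}\nabla^2\int\ln s\,dm_z(s).$$

The measures $m_z$ exist whenever the weighted graphs converge locally, by truncation and the method of moments. For example, let $a$ be a finitely supported function on a group, whose support generates the group. Let $A_n$ be convolution by $a$ on finite quotients that converge locally to the group, plus i.i.d. diagonal noise. Then the eigenvalue distributions converge to the Brown measure of the corresponding random operator on the group. Other examples are locally convergent regular digraphs that expand, and locally convergent connected graphs of bounded degree with i.i.d. noise in both directions of every edge and on the diagonal.

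**Lemma 5.2 (No scaling is needed).** For every $\varepsilon>0$ there are $\eta>0$ and $n_0$, depending only on $\varepsilon$, $\sigma$, $\Delta$ and $K$, such that every balanced $\Delta$-sparse perturbation of size $\sigma$ with $n\ge n_0$ satisfies
$$\mathrm E\,F_\eta(A,0)\le\mathrm E\ln|\det A|+\varepsilon n .$$

*Proof.* Assume $\varepsilon\le1$, and take $\eta$ and $g$ from Theorem 4.2. The function $\Phi(g)=\mathrm E\,F_\eta(A,g)$ is convex. Under transitivity, it is invariant under the group, and the average of $g$ over the group is constant. Under reciprocity, it is even. In both cases $\Phi(0)\le\Phi(g)$, as required.

Now assume expansion, and let $\lambda=\ln(1/\eta)$. Taking expectations in Proposition 2.1(f) gives $\operatorname{var}(g)\le C\lambda n$. Shift $g$ to have median zero. Applying expansion to its level sets gives
$$\int_0^\infty\big|\{i:|g_i|>t\}\big|\,dt\le\Delta\operatorname{var}(g)\le C_1\lambda n .$$
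So there is an $M\in[\lambda,\lambda e^{C_1\lambda/\varepsilon}]$ for which $S=\{i:|g_i|>M\}$ satisfies $M|S|\le\varepsilon n$.

Let $A'$ be $A$ with $S$ deleted, and let $\eta'=\eta e^{-2M}$. By parts (e), (b) and (e) of Proposition 2.1, in that order,
$$\Phi(g)\ge\mathrm E\,F_\eta(A',g)-\lambda|S|\ge\mathrm E\,F_{\eta'}(A',0)-\lambda|S|\ge\mathrm E\,F_{\eta'}(A,0)-CM|S| .$$
The number $\eta'$ is bounded below in terms of $\varepsilon$, $\sigma$, $\Delta$ and $K$, and $F$ is increasing in $\eta$. Rescaling $\varepsilon$ finishes the proof. ∎

*Proof of Theorem 5.1.* Fix $z$. The matrices $A_n-z$ are balanced and sparse, with a larger $\Delta$. Their mean singular value distributions have bounded second moments, so
$$\frac1n\mathrm E\,F_\eta(A_n-z,0)\to\frac12\int\ln(\eta^2+s^2)\,dm_z(s).$$
As $\eta\to0$, the right side decreases to $\int\ln s\,dm_z(s)$. By Proposition 2.1(a) and Lemma 5.2, $\frac1n\mathrm E\ln|\det(A_n-z)|$ converges to this number. By Lemma A.1, the limit is finite and the convergence also holds in probability. Now apply Lemma C.1. ∎

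## 6 Smoothed analysis of lattice operators and Toeplitz matrices

Let $a(\zeta)=\sum_ka_k\zeta^k$ be a Laurent polynomial in $d$ variables, with exponents satisfying $\|k\|_\infty\le r$. We assume that $a_{e_j}$ and $a_{-e_j}$ are non-zero for each standard basis vector $e_j$. Any other basis of $\mathbb Z^d$ would do, after a change of coordinates.

Let $\xi_x$, for $x\in\mathbb Z^d$, be i.i.d. noise variables. For $0\le\sigma\le1$, define
$$(H\psi)(x)=\sum_ka_k\psi(x+k)+\sigma\xi_x\psi(x).$$
Let $H_\Omega$ be the principal submatrix on a finite set $\Omega$, and let $H^{\rm per}_L$ be the same operator on the torus $(\mathbb Z/L\mathbb Z)^d$. When $\sigma=0$, $H_\Omega$ is a multilevel Toeplitz matrix. The Hatano–Nelson model is the case $a(\zeta)=\sum_j(e^{b_j}\zeta_j+e^{-b_j}\zeta_j^{-1})$.

**Definition 6.1 (Width).** A finite set $\Omega\subset\mathbb Z^d$ has *width at least* $L\ge1$ if, for every integer $k\ge1$, at most $k|\Omega|/L$ of its points are within $\ell_\infty$-distance $k$ of its complement.

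Cubes have width proportional to their side. We call $\Omega$ connected if it is connected by nearest-neighbor steps.

Identify $\mu\in\mathbb R^d$ with the linear scaling $x\mapsto\mu\cdot x$. Let $Q_\ell=\{0,\dots,\ell-1\}^d$. For $0<\eta\le1/2$, define
$$\Phi_\Omega(g)=\mathrm E\,F_\eta(H_\Omega-z,g),\qquad R^\sigma_\eta(z,\mu)=\lim_{\ell\to\infty}\frac{\Phi_{Q_\ell}(\mu)}{\ell^d},\qquad R^\sigma(z,\mu)=\inf_\eta R^\sigma_\eta(z,\mu).$$
Lemma 6.3 shows that the limit exists. The function $R^\sigma(z,\mu)$ is convex in $\mu$. It is the mean logarithm of the limiting singular values of $H^\mu-z$, so $\frac1{2\pi}\nabla^2R^\sigma(z,0)$ is the Brown measure of $H$. For $\sigma=0$ it is the Ronkin function
$$R^0(z,\mu)=\int_{[0,2\pi]^d}\ln\big|a(e^{\mu+i\theta})-z\big|\,\frac{d\theta}{(2\pi)^d}.\tag{6.1}$$

**Theorem 6.2 (Eigenvalues on lattices).** Let $\Omega_L$ be connected sets of width at least $L$. As $L\to\infty$, the following limits hold weakly, in probability.

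(a) For fixed $\sigma>0$, the eigenvalue distribution of $H^{\rm per}_L$ converges to $\frac1{2\pi}\nabla^2R^\sigma(z,0)$.

(b) For fixed $\sigma>0$, the eigenvalue distribution of $H_{\Omega_L}$ converges to $\frac1{2\pi}\nabla^2\inf_\mu R^\sigma(z,\mu)$.

(c) If $\sigma=\sigma_L\to0$ and $\ln(1/\sigma_L)=o(L^{1/3})$, the eigenvalue distribution of $H_{\Omega_L}$ converges to $\frac1{2\pi}\nabla^2\inf_\mu R^0(z,\mu)$.

For the rest of this section we fix $z$ and write $\lambda=\ln(1/\eta)$. Constants may depend on $a$, $d$, $K$ and $z$, but not on $\sigma$, $\eta$, $\mu$ or $\Omega$.

### 6.1 Linear scalings

**Lemma 6.3 (Boundary effects).** The limit $R^\sigma_\eta$ exists, and
$$\Big|\frac{\Phi_{Q_\ell}(\mu)}{\ell^d}-R^\sigma_\eta(z,\mu)\Big|\le\frac{C(\lambda+|\mu|)}\ell,\qquad\Big|\frac{\Phi_\Omega(\mu)}{|\Omega|}-R^\sigma_\eta(z,\mu)\Big|\le\frac{C(\lambda+|\mu|)}{\sqrt L}$$
for every $\Omega$ of width at least $L$. Moreover, $R^\sigma_\eta(z,\mu)$ is the limit of $L^{-d}\,\mathrm E\,F_\eta(H^{\rm per}_L-z,0)$ when each $a_k$ is replaced by $a_ke^{\mu\cdot k}$.

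*Proof.* By Proposition 2.1(e), deleting a site changes $\Phi_\Omega(\mu)$ by at most $C(\lambda+|\mu|)$. Place translates of $Q_\ell$ on a grid of spacing $\ell+r$, and keep those contained in $\Omega$. No entry of $H$ joins two of them, and they cover all but $C|\Omega|(1/\ell+\ell/L)$ sites. Hence
$$\Big|\frac{\Phi_\Omega(\mu)}{|\Omega|}-\frac{\Phi_{Q_\ell}(\mu)}{\ell^d}\Big|\le C(\lambda+|\mu|)\Big(\frac1\ell+\frac\ell L\Big).$$
Letting $\Omega$ run through large cubes proves that the limit exists and gives the first bound. Taking $\ell=\lceil\sqrt L\rceil$ gives the second. For the torus, deleting $O(L^{d-1})$ sites leaves a cube. ∎

When $\sigma=0$, the torus matrix is normal, and its eigenvalues are the values of $a(e^{\mu+i\theta})$ on a grid. Passing to the limit in the Riemann sums, and then letting $\eta\to0$, proves (6.1).

### 6.2 Arbitrary scalings

Let $W^\sigma(\eta)=\inf_\mu R^\sigma_\eta(z,\mu)$. Note that $-\lambda\le W^\sigma(\eta)\le C$.

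**Lemma 6.4 (Linear scalings are almost optimal).** If $\Omega$ has width at least $L$, then for every non-random scaling $g$,
$$\frac{\Phi_\Omega(g)}{|\Omega|}\ge W^\sigma(\eta)-\frac{C\lambda}{L^{1/3}}.$$

*Proof.* Let $N=|\Omega|$. The claim is trivial for bounded $L$, so assume $L$ is large. We may also assume $\Phi_\Omega(g)\le\Phi_\Omega(0)\le CN$. Write $\partial_jg(x)=g(x+e_j)-g(x)$. Applying Proposition 2.1(f) to the nearest-neighbor entries in both directions gives
$$\sum_j\ \sum_{x,\,x+e_j\in\Omega}|\partial_jg(x)|\le C\lambda N.\tag{6.2}$$

We will average the translates of $g$. Let $\ell=\lceil L^{1/3}\rceil$ and $Q=Q_\ell$, and define
$$\omega(x)=\min\Big(1,\frac{(\operatorname{dist}_\infty(x,\Omega^c)-\ell)_+}{\ell^2}\Big),\qquad N'=\sum_x\omega(x).$$
The width assumption gives $N'\ge(1-C/\ell)N$. If $\omega(x)>0$, then every point within distance $\ell$ of $x$ lies in $\Omega$. For $y\in Q$, let
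$$\bar g(y)=\frac1{N'}\sum_x\omega(x)\,g(x+y).$$

Put $\Psi_\Omega=\Phi_\Omega+\lambda|\Omega|$. By Proposition 2.1, $\Psi_\Omega$ is non-negative, convex in $g$, increasing in $\Omega$, and additive over sets that no entry of $H$ joins. So, for each residue class $t$ modulo $(\ell+r)\mathbb Z^d$,
$$\Psi_\Omega(g)\ge\sum_{x\equiv t}\omega(x)\,\Psi_Q\big(g(x+\cdot)\big).$$
Here we used that $H_{x+Q}$ and $H_Q$ have the same law. Averaging over $t$ and applying Jensen's inequality gives
$$\Psi_\Omega(g)\ge\frac{N'}{(\ell+r)^d}\,\Psi_Q(\bar g).\tag{6.3}$$

Next we show that $\bar g$ is nearly linear. Let $\mu_j=\frac1{N'}\sum_x\omega(x)\partial_jg(x)$. By (6.2), $|\mu|\le C\lambda$. The function $\omega$ is $\ell^{-2}$-Lipschitz, so whenever $y$ and $y+e_j$ lie in $Q$,
$$|\partial_j\bar g(y)-\mu_j|=\frac1{N'}\Big|\sum_x\big(\omega(x-y)-\omega(x)\big)\partial_jg(x)\Big|\le\frac{C\lambda}\ell .$$
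Two sites of $Q$ joined by an entry of $H$ are also joined by at most $dr$ nearest-neighbor steps in $Q$. Proposition 2.1(c) and Lemma 6.3 therefore give
$$\Psi_Q(\bar g)\ge\Psi_Q(\mu)-C\lambda\ell^{d-1}\ge\ell^d\big(W^\sigma(\eta)+\lambda-C\lambda/\ell\big).$$
Substitute this into (6.3), and use $0\le W^\sigma(\eta)+\lambda\le C\lambda$. ∎

### 6.3 Proof of Theorem 6.2

By Lemmas A.1 and C.1, it suffices to find the limit of the expected normalized logarithm of the determinant, for each $z$. The matrices $H_{\Omega_L}-z$ and $H_L^{\rm per}-z$ are $\Delta$-sparse for some $\Delta$ depending on $a$, $d$ and $z$. For the tour, traverse a nearest-neighbor spanning tree once in each direction.

**Part (a).** The torus is transitive. By Proposition 2.1(a) and Lemmas 5.2 and 6.3, the limit is $R^\sigma(z,0)$. It is finite by Lemma A.1.

**Part (b).** Write
$$u_L=\frac{\mathrm E\ln|\det(H_{\Omega_L}-z)|}{|\Omega_L|},\qquad U^\sigma=\inf_\mu R^\sigma(z,\mu)=\inf_\eta W^\sigma(\eta).$$
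For every fixed $\eta$ and $\mu$, Proposition 2.1(a) and Lemma 6.3 give
$$u_L\le R^\sigma_\eta(z,\mu)+C(\lambda+|\mu|)L^{-1/2}.\tag{6.4}$$
Given $\varepsilon>0$, take $p$ from Theorem 4.2. That theorem and Lemma 6.4 give, for large $L$,
$$u_L\ge W^\sigma\big((\sigma/2)^p\big)-\varepsilon-Cp\ln(2/\sigma)\,L^{-1/3}.\tag{6.5}$$
For fixed $\sigma$, these bounds show that $u_L\to U^\sigma$. The limit is finite by Lemma A.1.

**Part (c).** We first check that $U^0$ is finite. By Mahler's inequality [Mah62], every coefficient of a Laurent polynomial is at most a constant, depending only on its degrees, times the exponential of its mean log-modulus on the unit torus. With (6.1), this gives
$$R^0(z,\mu)\ge\ln\max\big(|a_{e_1}|e^{\mu_1},\,|a_{-e_1}|e^{-\mu_1}\big)-C\ge-C .$$

By Proposition 2.1(d),
$$|R^\sigma_\eta(z,\mu)-R^0_\eta(z,\mu)|\le\sigma/(2\eta).\tag{6.6}$$
Together with (6.4), this gives $\limsup u_L\le U^0$.

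For the lower bound, the last term of (6.5) tends to zero by hypothesis, since $p$ does not depend on $\sigma$. It remains to estimate $\varphi_\sigma(p)$, where
$$\varphi_\sigma(t)=W^\sigma\big((\sigma/2)^t\big).$$
By (6.6), both $\varphi_\sigma(1/4)$ and $\varphi_\sigma(1/2)$ tend to $U^0$ as $\sigma\to0$. The function $\varphi_\sigma$ is convex, because $R^\sigma_\eta(z,\mu)$ is jointly convex in $(\mu,\ln\eta)$. Hence
$$\varphi_\sigma(p)\ge\varphi_\sigma(1/2)-(4p-2)\big(\varphi_\sigma(1/4)-\varphi_\sigma(1/2)\big)\to U^0 .$$
So $\liminf u_L\ge U^0-\varepsilon$ for every $\varepsilon>0$. ∎

## 7 Conclusions and open problems

### 7.1 Generality of results

Theorem 3.1 uses only the noise on the diagonal. By conditioning, the other entries may have any joint law independent of that noise. The theorem bounds the inverse of the scaled matrix. It does not bound the norm of the scaled matrix or the growth factor of Gaussian elimination.

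All our results rely on the anti-concentration in Definition 1.1, so they do not cover discrete noise. Theorem 6.2 is proved for scalar symbols only.

### 7.2 A counter-example

The noise in Theorem 6.2(c) cannot be omitted. Consider
$$a(x,y)=x+x^{-1}+\tfrac14(x-x^{-1})(y+y^{-1})$$
on the $L\times L$ square. It satisfies our hypothesis in the basis $(1,0),(1,1)$.

Let $S$ be the $L\times L$ shift matrix and $Y=S+S^T$. The unperturbed matrix is
$$S\otimes(1+Y/4)+S^T\otimes(1-Y/4).$$
Diagonalizing $Y$ splits it into tridiagonal blocks with off-diagonal entries $1\pm t/4$, where $|t|<2$. Each block is similar to a real symmetric matrix, by a diagonal matrix of condition number at most $3^{L/2}$. So all the eigenvalues are real. By the Bauer–Fike theorem, they are probably within $o(1)$ of the real axis when $\sigma=2^{-L}$.

On the other hand, $a$ is invariant under $y\mapsto y^{-1}$ and under $(x,y)\mapsto(x^{-1},-y)$. So $R^0(z,\mu)$ is even in each coordinate of $\mu$, and by convexity it is minimized at $\mu=0$. In the range of Theorem 6.2(c), the limit is therefore the law of
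$$2\cos\theta+i\sin\theta\cos\phi$$
for independent uniform $\theta$ and $\phi$. This law fills an ellipse and gives no mass to the real axis.

### 7.3 Open problems

- Can the exponent $2/3$ in (3.2) be raised to $1$? Diagonal matrices with real noise show that it cannot be larger.
- Do Theorems 5.1 and 6.2 hold for Bernoulli noise?
- Does Theorem 5.1 hold for random regular digraphs of fixed degree with no added noise?

The counter-example leaves a gap between noise of size $\exp(-L^{1/3})$ and noise of size $2^{-L}$. We expect the second scale to be the true one.

**Conjecture 1.** Theorem 6.2(c) holds on cubes of side $L$ whenever $\sigma_L\to0$ and $\ln(1/\sigma_L)=o(L)$.

## Appendix A: Concentration

**Lemma A.1.** Let $A$ be a $\Delta$-sparse perturbation of size $\sigma$. Then $\mathrm E\ln|\det A|\ge n(\ln(\sigma/K)-1)$. Moreover, for every $\eta\ge0$, every non-random $g$ and every $0<\varepsilon\le1$,
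$$\Pr\big[\,|F_\eta(A,g)-\mathrm E\,F_\eta(A,g)|\ge\varepsilon n\,\big]\le2e^{-c\varepsilon^2n},$$
where $c>0$ depends only on $\Delta$ and $K$.

*Proof.* For a noise variable $\xi$ and any $w$, the variable $K|\xi-w|$ stochastically dominates the uniform distribution on $[0,1]$. Hence
$$\mathrm E\ln|\xi-w|\ge-\ln K-1,\qquad\mathrm E|\xi-w|^{-1/2}\le2\sqrt K .$$
The ratio of the $k$th leading principal minor of $A$ to the previous one is $\sigma(X_{kk}-w)$, with $w$ independent of $X_{kk}$. This proves the first claim.

Write $F=F_\eta(A,g)$, and fix all noise variables but one, $\xi$. By (2.1), $e^{2F}$ is a sum of squared moduli of affine functions of $\xi$. So it is either constant or proportional to $|\xi-w|^2+b$, for some $w\in\mathbb C$ and $b\ge0$. Replacing $\xi$ by an independent copy $\xi'$ changes $F$ by at most
$$T=\Big|\ln\frac{|\xi'-w|}{|\xi-w|}\Big|.$$
By symmetry and the Cauchy–Schwarz inequality,
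$$\mathrm E\,e^{T/4}\le2\,\mathrm E\Big(1+\frac{|\xi-\xi'|}{|\xi-w|}\Big)^{1/4}\le C,$$
uniformly in $w$.

Reveal the noise variables one at a time. There are at most $\Delta n$ of them. By Jensen's inequality, each martingale difference $D$ of $F$ has conditional expectation $\mathrm E\,e^{|D|/4}\le C$. As $D$ has conditional mean zero, it follows that $\mathrm E\,e^{tD}\le e^{C't^2}$ for $|t|\le1/8$. Multiplying these bounds and applying Markov's inequality proves the second claim. ∎

## Appendix B: Counting scalings

**Lemma B.1.** Let $i_0,\dots,i_m$ be a walk that visits all of $[n]$. Let $M>0$, and let $k\ge1$ be an integer. There is a set $\mathcal G\subset\mathbb R^n$ of size at most $(2e(m+k)/k)^k$ such that every $h$ with $h_{i_0}=0$ and $\operatorname{var}(h)\le kM$ is within $\ell_\infty$-distance $M$ of a member of $\mathcal G$.

*Proof.* Interpolate $t\mapsto h_{i_t}$ linearly on $[0,m]$, and start a marker at $0$. Whenever the function reaches distance $M$ from the marker, move the marker to the current value of the function. Each move uses up variation at least $M$, so there are at most $k$ moves.

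Let $g_i$ be the position of the marker at the first visit to $i$. Then $\|g-h\|_\infty\le M$. The vector $g$ is determined by the signs of the moves and by the number of moves in each of the $m$ unit intervals. This leaves at most $2^k\binom{m+k}k$ possibilities. ∎

## Appendix C: From determinants to eigenvalues

This step is standard; see [TV10, BC12].

**Lemma C.1.** Let $A_n$ be random $n\times n$ matrices with $\mathrm E\|A_n\|_F^2=O(n)$. Suppose that $u_n(z)=\frac1n\ln|\det(A_n-z)|$ converges in probability to a finite, non-random $U(z)$, for every $z$. Then $\nu_{A_n}$ converges weakly, in probability, to $\frac1{2\pi}\nabla^2U$.

*Proof.* By Schur's inequality, $\mathrm E\int|w|^2\,d\nu_{A_n}(w)$ is bounded, which gives tightness. On any disc, the integral of $\ln^2|w-z|$ over $z$ is $O(1+|w|^2)$. So $u_n$ is bounded in $L^2$ of the product of the probability space and the disc, and therefore converges to $U$ in $L^1$ of that product. For smooth compactly supported $f$, it follows that
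$$\int f\,d\nu_{A_n}=\frac1{2\pi}\int u_n\nabla^2f\ \to\ \frac1{2\pi}\int U\,\nabla^2f$$
in probability. ∎
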